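\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{algorithm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\phase}[1]{\par\vspace*{0.2cm}\noindent\emph{#1}\par}
\newcommand{\bigO}{\mathcal{O}}

\begin{document}

\title{Routing in congestion plus dilation without central control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Leighton, Maggs and Rao used the Lov\'asz Local Lemma to prove that packets on fixed paths of
congestion $C$ and dilation $D$ can always be delivered in $\bigO(C+D)$ rounds \cite{LMR94}.
Their schedule requires a view of the entire instance. For nodes that decide on their own, they
obtained $\bigO(C+D\log N)$ rounds, where $N$ is the size of the instance. Rabani and Tardos
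improved on this \cite{RT96}, and Ostrovsky and Rabani reached
$\bigO(C+D+\log^{1+\varepsilon}N)$ \cite{OR97}. Whether $\bigO(C+D)$ can be achieved online has
remained open. We show that it cannot. For every $A$ there is an $\varepsilon>0$ such that no
randomized protocol always finishes in $A(C+D)+\log^{\varepsilon}N$ rounds, even if the nodes know
the network and exchange control messages of any size. On the other hand, control messages of
polylogarithmic size suffice to finish in $\bigO(C+D+\sqrt{\log N}\,(\log\log N)^{\bigO(1)})$
rounds. The protocol has the nodes construct witness trees, in the manner of Moser \cite{Mos08},
and then repairs each tree in isolation.
\end{abstract}

\section{Introduction}

A \emph{network} is a finite graph whose nodes are processors. A \emph{packet} comes with a path
in the network that repeats no edge, and an \emph{instance} is a finite set of packets. Its
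\emph{congestion} is the largest number of paths through one edge, and its \emph{dilation} is the
length of its longest path. We write $C$ and $D$ for upper bounds on these two numbers, and $N$ for
an upper bound on the number of nodes plus the total length of the paths. Nodes and packets have
distinct identifiers of $\bigO(\log N)$ bits. Logarithms are binary.

Time passes in synchronous \emph{rounds}. In a round, every edge can move one packet forward along
its path, and any number of packets may wait at a node. A \emph{schedule} says which packets move
when. A \emph{protocol} is a randomized program by which the nodes make these decisions themselves.
At the start, a node knows $C$, $D$, $N$, its incident edges, and the packets that originate there
together with their paths. In every round it may send a \emph{control message} to each neighbour.
All rounds count towards the time of a protocol, including those spent on communication alone.
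\emph{With high probability} means with probability $1-N^{-a}$, for a constant $a$ that may be
chosen at will.

Congestion and dilation are both lower bounds on the length of a schedule. Leighton, Maggs and Rao
\cite{LMR94} proved, by repeated use of the Lov\'asz Local Lemma \cite{EL75}, that a schedule of
length $\bigO(C+D)$ always exists. Leighton, Maggs and Richa \cite{LMR99} showed how a central
authority can find one in polynomial time.

The first protocol, also from \cite{LMR94}, takes $\bigO(C+D\log N)$ rounds. Rabani and Tardos
\cite{RT96} lowered this to $\bigO(C)+(\log^*N)^{\bigO(\log^*N)}D+\log^{\bigO(1)}N$. The strongest
general bound we know of is $\bigO(C+D+\log^{1+\varepsilon}N)$, due to Ostrovsky and Rabani
\cite{OR97}. Rothvo\ss{} \cite{Rot13} records as open whether some online algorithm achieves
$\bigO(C+D)$. A lower bound in \cite{LMR94} rules this out for deterministic rules that ignore the
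remaining paths of the packets, but it does not apply to general protocols.

Two other lines of work bear on the problem. If all paths are shortest paths, then
$\bigO(C+D+\log N)$ rounds suffice \cite{MV99}; we make no such assumption. And the Local Lemma
itself has distributed versions that run in $(\log\log N)^{\bigO(1)}$ rounds
\cite{FG17,RG20,HMN22,FGH26}. In our setting, however, one of their rounds involves all packets
that meet a given path and so costs about $D$ actual rounds. A protocol that is to finish in
$\bigO(C+D)$ can afford only a constant number of these.

We answer the question in the negative and show that the necessary additive term is a power of
$\log N$. The exponent is positive (Section \ref{seclower}) and at most $1/2+o(1)$ (Section
\ref{secupper}). The lower bound holds for all protocols. The upper bound sends control messages
back and forth along the paths. It therefore does not supersede \cite{OR97} if information may
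travel only together with the packets.

Our protocol rests on an idea of Moser \cite{Mos08}. After a random assignment has been drawn, his
algorithm itself constructs witness trees whose members bring in variables not seen before. The
trees determine which variables are reassigned, and the new values are found by exhaustive search.
Moser solves adjacent trees jointly. We cannot, because a chain of adjacent trees may stretch too
far through the network. Instead every tree is repaired on its own, at the price of a small error
on each edge that it touches. An edge suffers only if many trees meet there, and each of these is
unlikely by itself. For $C=D=L$ the two effects multiply to a failure probability of roughly
$2^{-L^2}$, where random delays alone give $2^{-L}$ at best.

\section{A protocol built on witness trees}
\label{secupper}

\begin{theorem}
\label{upper}
There are a constant $c$ and a protocol with control messages of $\log^{\bigO(1)}N$ bits that, with
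high probability, delivers all packets within
\[
 \bigO\bigl(C+D+\min\{C,D,\sqrt{\log N}\}\cdot(\log\log N)^c\bigr)
\]
rounds.
\end{theorem}

We may suppose that $N$ is large. Put $\lambda=\log\log N$, and call a message \emph{short} if it
has $\log^{\bigO(1)}N$ bits. We use three known facts. In the last two, the vertices of a graph
have identifiers of $\bigO(\log N)$ bits and talk to their neighbours in synchronous rounds.
\begin{itemize}
\item[(F1)] A sum of independent indicator variables with mean at most $\mu$ reaches a value
$t\ge6\mu$ with probability at most $2^{-t}$.
\item[(F2)] In a graph of maximum degree at most $\Delta\ge2$, one can deterministically find an
independent set that comes within distance $\bigO(\log\Delta)$ of every vertex, using
$\bigO(\log\Delta+\log^*N)$ rounds and messages of $\bigO(\log N)$ bits. (Run the ruling set
algorithm of \cite{AGLP89} on the $\bigO(\Delta^2)$-colouring of \cite{Lin92}.)
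\item[(F3)] Consider at most $n$ events determined by independent variables with finite ranges.
Suppose that each has probability at most $p$ and shares variables with at most $d\ge1$ others,
where $4pd\le1$. Then some assignment avoids all of them \cite{EL75}. A deterministic algorithm on
the dependency graph finds one in $(\log n+\log^*N)^{\bigO(1)}$ rounds (\cite{RG20}; see
\cite[Theorem 3]{FHJM26} for long identifiers).
\end{itemize}

These tools give a protocol that is too slow by a power of $\lambda$. It will serve as a
subroutine, and we prove it correct at the end of the section.

\begin{lemma}
\label{planner}
There is a constant $b\ge1$ with the following property. If $C,D=\bigO(\log N)$, then with high
probability the nodes can compute a schedule of length $\bigO(C+D)$ in $\bigO(D\lambda^b)$ rounds,
using short messages.
\end{lemma}

The main task is to cut an instance into parts whose congestion and dilation are both smaller by a
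factor of about $\lambda^b$. For now, let $C,D\le L$, where
\[
 \sqrt{\log N}\,\lambda^{2b+1}\le L=\bigO(\log N).
\]
Set $Q=\lceil\lambda^b\rceil$, $w=\lceil L/Q\rceil$ and $\beta=\lceil\log(4L^3)\rceil$. Then
\begin{equation}
\label{params}
 L\le Qw\le2L,\qquad w\ge\tfrac12\sqrt{\log N}\,\lambda^{b+1},\qquad \beta=\bigO(\lambda).
\end{equation}
Cut every path into consecutive \emph{pieces} of $w$ edges, the last one possibly shorter, and
number them $0,1,\dots$, up to at most $Q-1$. Each packet will receive a \emph{delay}
$d\in\{0,\dots,Q-1\}$ and will traverse its piece $j$ during \emph{frame} $j+d$.

The \emph{group} $S(e,j)$ consists of the packets that have the edge $e$ in their piece $j$. Groups
are labelled by the pair $(e,j)$, and each is managed by an endpoint of its edge. A group $S$ is
\emph{overloaded} if more than $6(|S|+w)/Q$ of its packets have one and the same delay. Let $H_j$
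be the graph on the non-empty groups with index $j$ in which two groups are adjacent if they share
a packet. Its degrees are at most $Lw\le L^2$. Adjacent groups lie on a common piece, so a round of
communication in $H_j$ costs only $\bigO(w)$ rounds in the network. This is what allows us to break
symmetry among the overloaded groups.

\begin{algorithm}
\caption{Isolated Tree Repair}
\label{alg}
\phase{STEP I: TENTATIVE DELAYS}
\begin{itemize}
\item[\textbf{1}] Every source draws an independent, uniformly random delay for each of its
packets, and announces path and delay to all nodes on the path.
\end{itemize}
\phase{STEP II: GROWING THE WITNESS TREES}
\begin{itemize}
\item[\textbf{2}] For all $j$ simultaneously, apply (F2) to the subgraph of $H_j$ induced by the
overloaded groups. The selected groups are the \emph{roots}. Roots with the same index are
\textbf{pairwise disjoint}.
\item[\textbf{3}] Attach every overloaded group to a nearest root by breadth-first search in that
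subgraph, breaking ties by identifiers. This yields \emph{witness trees} of depth at most
$\rho=\bigO(\lambda)$.
\item[\textbf{4}] Call a packet \emph{covered} if it belongs to an overloaded group. Its source
picks \textbf{one} tree that contains such a group, and this tree \emph{owns} the packet.
\end{itemize}
\phase{STEP III: REPAIR, TREE BY TREE}
\begin{itemize}
\item[\textbf{5}] The root of each tree collects the paths of the packets that the tree owns. Let
$k_e$ of them use the edge $e$. \textbf{Ignoring all other packets}, the root searches exhaustively
for new delays under which at most $6k_e/Q+\beta$ of its packets use $e$ in any one frame, for
every $e$. The new delays are announced along the paths. Uncovered packets keep their delays.
\end{itemize}
\phase{STEP IV: DELIVERY}
\begin{itemize}
\item[\textbf{6}] Regard the pieces of each frame as an instance. Apply Lemma \ref{planner} to all
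frames simultaneously, and then carry out the resulting schedules one after the other.
\end{itemize}
\end{algorithm}

The protocol is Algorithm \ref{alg}. We first check that its search cannot fail.

\begin{lemma}
\label{repair}
The delays sought in (5) exist for every tree.
\end{lemma}

\begin{proof}
Give the packets of the tree independent uniform delays. For an edge $e$ and a frame $f$, the
expected number of them that use $e$ in frame $f$ is at most $k_e/Q$. By (F1), this number exceeds
$6k_e/Q+\beta$ with probability at most $2^{-\beta}\le1/(4L^3)$. The event depends on at most $L$
packets, and each packet has an influence on at most $LQ\le L^2$ such events. The existence
statement in (F3) applies.
\end{proof}

For an edge $e$ and an index $j$, let $\mathcal N(e,j)$ be the set of groups that lie within
distance $\rho$ in $H_j$ of some group containing a packet that uses $e$. Put
$M=\lceil(a+2)Q\log N/w\rceil$. A \emph{composite witness} is a family of $M$ pairwise disjoint
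groups taken from a single set $\mathcal N(e,j)$. It \emph{occurs} if all its groups are overloaded
under the tentative delays.

\begin{lemma}
\label{nowitness}
With probability at least $1-N^{-a}$, no composite witness occurs.
\end{lemma}

\begin{proof}
By (F1), a given group is overloaded with probability at most $Q2^{-6w/Q}$. Disjoint groups depend
on different delays, so they are overloaded independently. At most $L$ packets use $e$, and each
lies in at most $w$ groups with index $j$. Hence
$|\mathcal N(e,j)|\le Lw(L^2+1)^\rho=2^{\bigO(\lambda^2)}$. By \eqref{params}, $w/Q$ is of larger
order than $\lambda^2$. The probability that a composite witness in $\mathcal N(e,j)$ occurs is
therefore at most
\[
 \bigl(2^{\bigO(\lambda^2)}\,Q\,2^{-6w/Q}\bigr)^M\le2^{-Mw/Q}\le N^{-a-2}.
\]
At most $NQ\le N^2$ of the sets $\mathcal N(e,j)$ are non-empty.
\end{proof}

\begin{lemma}
\label{core}
With high probability, Algorithm \ref{alg} delivers all packets in $\bigO(L)$ rounds and uses short
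messages only.
\end{lemma}

\begin{proof}
Suppose that no composite witness occurs. We fix an edge $e$ and a frame $f$ and count the packets
that use $e$ in frame $f$ after the repair.

The uncovered ones in $S(e,j)$ have tentative delay $f-j$. If $S(e,j)$ is overloaded there are
none, and otherwise there are at most $6(|S(e,j)|+w)/Q$. The groups $S(e,j)$ have at most $L$
packets in total. Summing over $j$ gives at most $6(L+Qw)/Q\le12w$ uncovered packets.

If a tree with index $j$ owns a packet that uses $e$, then its root lies in $\mathcal N(e,j)$.
Roots with the same index are disjoint and overloaded, so there are fewer than $M$ such trees for
each $j$, and fewer than $QM$ altogether. Every covered packet has exactly one owner, so their
numbers $k_e$ add up to at most $L$. The covered packets thus contribute at most
$6L/Q+QM\beta\le6w+QM\beta$. By \eqref{params},
\[
 QM\beta\le Q\beta+\frac{(a+2)Q^2\beta\log N}{w}
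 =\bigO\Bigl(\lambda^{b+1}+\frac{\lambda^{2b+1}\log N}{w}\Bigr)=o(w).
\]
Every frame therefore has congestion at most $19w$ and dilation at most $w$.

Steps I to III take $\bigO(D+w\lambda)=\bigO(L)$ rounds. In Step IV, with high probability, the
computation takes $\bigO(w\lambda^b)=\bigO(L)$ rounds, and each of the fewer than $2Q$ frames is
then carried out in $\bigO(w)$ rounds.

Finally we bound the messages. A maximal disjoint family of overloaded groups in $\mathcal N(e,j)$
has fewer than $M$ members, so $\mathcal N(e,j)$ contains at most $M(L^2+1)$ overloaded groups. The
tree rooted at $S(e,j)$ lies inside $\mathcal N(e,j)$. Hence every tree, with all its paths, has a
short description. An edge of the network lies on at most $L$ pieces, and each piece serves at most
$w$ groups. So the combined traffic on an edge in one round is short as well.
\end{proof}

We still owe the proof of Lemma \ref{planner}, which combines known techniques. The next lemma is a
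variant of the splitting algorithm of \cite{HMN22} and goes back to Beck's method \cite{Bec91}. We
are given $N^{\bigO(1)}$ \emph{items} and \emph{rows}, where a row is a set of items with a
coefficient $\pm1$ for each. Communication takes place between a row and its items.

\begin{lemma}
\label{split}
There is a constant $s_0$ such that the following holds for $s_0\le s=\bigO(\log N)$. Suppose that
every row has at most $s$ items and every item lies in at most $s^3$ rows. Then with high
probability one can give each item a sign, in $\lambda^{\bigO(1)}$ rounds and with short messages,
so that the weighted sum of the signs in each row has absolute value at most $s/\log^2s$.
\end{lemma}

\begin{proof}
Let $q=\lceil4\log^2s\rceil$ and $\tau=s/q$. Every item joins one of $q$ classes at random. A row
with more than $2\tau$ items in one class is \emph{alarmed} from the start. Now process the classes
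in turn. An item of the current class draws a uniform sign, unless it lies in an alarmed row, in
which case it remains unsigned. After each class, every row whose sum so far exceeds $\tau$ in
absolute value becomes alarmed. The sum of an alarmed row never changes again, so all sums end up
at most $3\tau$ in absolute value.

We claim that $k$ pairwise disjoint rows are all alarmed with probability at most $e^{-k\sqrt s}$.
Specify for each of them whether it is alarmed from the start, by a positive sum, or by a negative
sum. Events of the first kind are independent and have probability at most $qe^{-\tau/3}$ each, by
the Chernoff bound. Now condition on the classes, and let $k'$ rows be of the other two kinds. Add
up their sums, each multiplied by its specified sign. This is a martingale with at most $k's$ steps
of size at most $1$, and it has to exceed $k'\tau$ if $k'>0$. By Azuma's inequality the probability
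is at most $e^{-k'\tau^2/(2s)}$. Summing over all specifications gives
$(qe^{-\tau/3}+2e^{-\tau^2/(2s)})^k$, which proves the claim for large $s_0$.

Let $H$ be the intersection graph of the rows, whose degrees are at most $s^4$. Consider the rows
that contain unsigned items, linked whenever they share an unsigned item, and take a component. Let
$R$ be a maximal disjoint family of alarmed rows in it. Every unsigned item lies in an alarmed row,
so every row of the component is within distance $2$ of $R$ in $H$. Consequently the component has
at most $3s^8|R|$ rows, and $R$ is connected in the power $H^5$. The degrees of $H^5$ are at most
$s^{21}$, so a given row lies in at most $(es^{21})^k$ connected sets of size $k$. As
$es^{21}e^{-\sqrt s}\le1/2$, the claim and a union bound show that with high probability
$|R|=\bigO(\log N)$ in all components.

Under uniform signs, the unsigned items of a row contribute more than $\tau$ in absolute value with
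probability at most $2e^{-\tau^2/(2s)}\le1/(4s^4)$. Apply (F3) to each component, with
$n=\log^{\bigO(1)}N$. The algorithm can be simulated by flooding the description of the component,
which is short. In the end every sum has absolute value at most $4\tau\le s/\log^2s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{planner}]
As in \cite{Rot13}, we remove the uncertainty about the crossing times one scale after the other.
Fix a constant $i_0\ge1$ with $2^{i_0+2}\ge s_0$, and let $k=\max\{i_0,\lceil\log C\rceil\}$.
Number the edges of each path by $x=0,1,\dots$. For $i_0\le i<k$, cut each path into
\emph{$i$-blocks} of $\ell_i=2^i(i+1)^2$ edges. Every block will receive a bit. Let $\xi_i(\pi,x)$
be the bit of the $i$-block that contains edge $x$ of the packet $\pi$. For $i_0\le i\le k$ put
\[
 t_i(\pi,x)=x+\sum_{i'=i_0}^{k-1}2^{i'}\Bigl\lfloor\frac{x}{\ell_{i'}}\Bigr\rfloor
 +\sum_{i'=i}^{k-1}2^{i'}\xi_{i'}(\pi,x),
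 \qquad J_i(\pi,x)=\bigl[t_i(\pi,x),\,t_i(\pi,x)+2^i\bigr).
\]
The packet is to cross edge $x$ at time $t_{i_0}(\pi,x)$. These times increase strictly with $x$,
since at the border of an $i$-block the first sum gains $2^i$ and the second loses at most $2^i$.
They are at most $3D+2^k=\bigO(C+D)$.

For an edge $e$ and an integer $y$, let $n_i(e,y)$ count the packets $\pi$ for which $e$ is edge
$x$ of $\pi$ and $y\in J_i(\pi,x)$. We choose the bits for $i=k-1,\dots,i_0$ so that
\[
 n_i(e,y)\le2^i\phi_i,\qquad\text{where }\phi_i=1+\sum_{i'=i}^{k-1}\frac{2}{(i'+2)^2}\le2.
\]
This holds for $i=k$ because $C\le2^k$. Assume it for $i+1$. The interval $J_i$ is the left or the
right half of $J_{i+1}$, according as the bit is $0$ or $1$. Take the $i$-blocks as items, with the
sign $+1$ standing for the bit $0$. For each pair $(e,y)$, form a row from the blocks that contain
$e$ and belong to packets counted by $n_{i+1}(e,y)$. The coefficient is $+1$ if $y$ lies in the
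left half of $J_{i+1}$ and $-1$ otherwise. If $\Sigma$ denotes the weighted sum of this row, then
$n_i(e,y)=(n_{i+1}(e,y)+\Sigma)/2$.

A row has at most $s=2^{i+2}$ items, and an item lies in at most $\ell_i2^{i+1}\le s^3$ rows. Lemma
\ref{split} gives $|\Sigma|\le2^{i+2}/(i+2)^2$, and the bound for $i$ follows.

In the end, at most $2^{i_0+1}$ packets want to cross any edge at any one time. Replacing each time
unit by that many rounds yields a schedule. There are $\bigO(\lambda)$ scales, and a round of
communication between rows and items costs $\bigO(D)$ rounds in the network. An edge lies in at
most $C$ blocks of each scale, so the messages stay short.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Suppose first that $C,D\le\log N$. By Lemma \ref{core},
$\bigO(C+D+\sqrt{\log N}\,\lambda^{2b+1})$ rounds suffice. Alternatively, cut the paths into pieces
of $z=\min\{C,D\}$ edges and regard the $j$-th pieces as an instance, for each $j$. Apply Lemma
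\ref{planner} to all these instances simultaneously and carry out the schedules in order. This
takes $\bigO(D+z\lambda^b+\lceil D/z\rceil C)=\bigO(C+D+z\lambda^b)$ rounds. We use the better of
the two methods.

Now let $L'=\max\{C,D\}>\log N$. Following \cite{LMR94}, cut the paths into pieces of
$z=\lceil\log N\rceil$ edges and delay each packet by a uniformly random number of frames below
$\lceil L'/z\rceil$. The expected number of packets on an edge in a frame is at most $z$. By (F1),
with high probability all frames have congestion $\bigO(\log N)$. Handle the $\bigO(L'/z)$ frames
one at a time by Algorithm \ref{alg}, in $\bigO(\log N)$ rounds each. The total is $\bigO(L')$.
\end{proof}

\section{An obstruction for all protocols}
\label{seclower}

We now show that an additive power of $\log N$ cannot be avoided. In this section the control
messages may have any size. Every node knows the whole network and all identifiers, and it is told
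at the start which packets will pass through it.

\begin{theorem}
\label{lower}
Let $C,D\ge2$ and $h=\log\log N/\log(CD)\ge26$. There is a network on which every protocol has an
instance that takes it more than
\[
 \tfrac1{128}\min\bigl\{CD,\sqrt{hCD}\bigr\}
\]
rounds with probability greater than $1/2$.
\end{theorem}

We will read off from a fast protocol an orientation of a graph in which sinks are very unlikely,
and exclude this by round elimination. That method is due to Brandt et al.\ \cite{BFH16}. Its use
on a graph known in advance follows Balliu et al.\ \cite{BKK23}. We begin with a standard
construction.

\begin{lemma}
\label{girth}
For integers $m,g\ge1$ and $K\ge2$ there is a bipartite graph $B$ with sides $U$ and
$V=V_1\cup\dots\cup V_m$ as follows. Every vertex of $U$ has exactly one neighbour in each $V_j$,
every vertex of $V$ has degree $K$, all cycles are longer than $2g$, and $|U|\le2^{(mK)^{2g}}$.
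\end{lemma}

\begin{proof}
In the free product of $m$ cyclic groups $\langle a_j\rangle$ of order $K$, let $W$ be the set of
reduced words with at most $g$ syllables. Then $|W|\le(mK)^g$. Let $\sigma_j$ be the permutation of
$W$ that acts as left multiplication by $a_j$ on every coset $\langle a_j\rangle x\subseteq W$ and
fixes all other points. A non-empty reduced word with at most $g$ syllables, evaluated in the
$\sigma_j$, maps the empty word to that same word. So it is not the identity, and in particular
$\sigma_j$ has order $K$.

Let $U$ be the group generated by the $\sigma_j$, so that $|U|\le|W|!\le2^{|W|^2}$. Let $V_j$ be
the set of left cosets of $\langle\sigma_j\rangle$, with adjacency given by membership. A cycle of
length $2k$ yields a reduced word with $k$ syllables that evaluates to the identity. Hence $k>g$.
\end{proof}

Fix integers $1\le m\le D/2$ and $0\le T\le m(C-1)$, and put
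\[
 K=mC,\qquad \ell=\lfloor D/m\rfloor-1\ge\frac{D}{4m},\qquad r=2\lfloor T/\ell\rfloor+2.
\]
Take the graph $B$ for $g=r+1$ and turn it into a network. Each $v\in V$ becomes a single edge,
called a \emph{station}. Each $\pi\in U$ is a potential packet. Its path crosses its stations in
the order $V_1,\dots,V_m$, and runs from one to the next along $\ell$ edges that no other path
uses. The length of the path is at most $D$.

We draw a random instance. Independently of the others, every station $v$ \emph{invites} a
uniformly random set $X_v$ of $C$ of its $K$ neighbours. A packet is \emph{present} if all its
stations invite it. The congestion is always at most $C$. The \emph{label} of $v\in V$ consists of
$X_v$ and the random bits of the two endpoints of the station. The label of $\pi\in U$ consists of
the random bits of the remaining nodes on its path. The labels are independent.

A \emph{rule of radius $i$} orients the edges of $B$. If $i$ is even, the direction of an edge is a
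function of the labels within distance $i$ of its endpoint in $V$. If $i$ is odd, it is a function
of the labels within distance $i$ of its endpoint in $U$. We require that an edge points from $v$
to $\pi$ only if $\pi\in X_v$. A \emph{sink} is a vertex with no outgoing edge. The \emph{error} of
a rule is the largest probability with which any one vertex is a sink.

\begin{lemma}
\label{reduction}
Suppose that under some protocol, each $\pi\in U$ has probability at most $p$ of being present and
undelivered after $T$ rounds. Then there is a rule of radius $r$ with error at most $p$.
\end{lemma}

\begin{proof}
Let $I_j$ be the set of rounds $t\le T$ with $(j-1)(C-1)<t\le j(C-1)$. For $v\in V_j$, direct the
edge from $v$ to $\pi$ if $\pi\in X_v$ and $\pi$ does not cross $v$ in a round of $I_j$. Otherwise
direct it from $\pi$ to $v$.

What happens at $v$ in the first $T$ rounds depends only on the initial states of the nodes within
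distance $T$ of that station. Different stations are at least $\ell$ edges apart. These nodes
therefore belong to vertices of $B$ within distance $2\lfloor T/\ell\rfloor+1$ of $v$, and their
initial states are determined by the labels within distance $r$ of $v$. So we have a rule of radius
$r$.

A station is never a sink, since it invites $C$ packets and at most $C-1$ can cross it during
$I_j$. If $\pi$ is a sink, then all its stations invite it, so it is present. Suppose that it is
delivered within $T$ rounds, and that it crosses its $j$-th station in round $t_j$. Then
$t_m\le m(C-1)$. For the smallest $j$ with $t_j\le j(C-1)$ we have $t_j>(j-1)(C-1)$, because the
$t_j$ are positive and increasing. Thus $t_j\in I_j$, and $\pi$ is not a sink.
\end{proof}

\begin{lemma}
\label{eliminate}
Let $1\le i\le r$ and $0<p\le1$. If there is a rule of radius $i$ with error at most $p$, then
there is one of radius $i-1$ with error at most $(K+1)p^{1/(K+1)}$.
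\end{lemma}

\begin{proof}
Put $\theta=p^{1/(K+1)}$. Consider an edge $\{y,z\}$, where $z$ is the endpoint that decides under
the old rule. Condition on the labels within distance $i-1$ of $y$. The new rule directs the edge
away from $y$ if the conditional probability that the old rule directs it towards $y$ is less than
$\theta$. Otherwise it directs the edge towards $y$. A direction that is conditionally certain is
preserved. By the parity convention, the labels conditioned on include that of the station of the
edge. Hence the requirement concerning $X_v$ still holds.

All cycles are longer than $2i+2$. So the sets of further labels that the neighbours of $y$ consult
are pairwise disjoint, and their old decisions are conditionally independent. If $y$ is a sink
under the new rule, it is therefore a sink under the old rule with conditional probability at least
$\theta^K$. It follows that $y$ is a new sink with probability at most $p/\theta^K=\theta$.

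If $z$ is a new sink, then either it is an old sink, or one of its edges $\{y,z\}$ points towards
$y$ under the old rule and away from $y$ under the new one. The latter has probability at most
$\theta$ for each edge. So $z$ is a new sink with probability at most $p+K\theta\le(K+1)\theta$.
\end{proof}

\begin{lemma}
\label{zero}
Every rule of radius $0$ has error at least $2^{-2K^2}$.
\end{lemma}

\begin{proof}
Let $p$ be the error. The $m$ edges at $\pi\in U$ are oriented independently. So one of them points
towards $\pi$ with probability at most $p^{1/m}$, and we let $\pi$ \emph{choose} the station of
such an edge. Counting edges gives $|U|=C|V|$. Hence some station $v$ is chosen by all members of a
set $Y$ of $C$ packets. With probability at least $2^{-K}$ we have $X_v=Y$. In that case, either
$v$ is a sink or an edge points from $v$ to a member of $Y$. Therefore
$2^{-K}\le p+Cp^{1/m}\le2^Kp^{1/m}$, and $p\ge2^{-2Km}\ge2^{-2K^2}$.
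\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
If $hD<C$, the claimed bound is less than $C$, and $C$ packets on a single edge suffice. Otherwise
let
\[
 m=\min\Bigl\{\lfloor D/2\rfloor,\bigl\lceil\sqrt{hD/C}\,\bigr\rceil\Bigr\},\qquad
 T=\Bigl\lfloor\tfrac1{128}\min\{CD,\sqrt{hCD}\}\Bigr\rfloor.
\]
Then $m(C-1)\ge\min\{CD/6,\sqrt{hCD}/2\}\ge T$, as the construction requires. Moreover
$m\le2\sqrt{hD/C}$, and so
\[
 4r+5\le\frac{32Tm}{D}+13\le\frac h2+13\le h.
\]

Put $p=2^{-(K+1)^{r+4}}$. If a rule of radius $r$ had error at most $p$, then $r$ applications of
Lemma \ref{eliminate} would give a rule of radius $0$ with error at most
\[
 (K+1)^2\,p^{(K+1)^{-r}}=(K+1)^2\,2^{-(K+1)^4}<2^{-2K^2},
\]
contrary to Lemma \ref{zero}. By Lemma \ref{reduction}, every protocol thus leaves some packet
undelivered after $T$ rounds with probability greater than $p$.

Our network consists of $1/p$ disjoint copies of the one above. Since $K+1\le CD$, the number of
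its nodes plus the total length of all potential paths is at most
\[
 3D\cdot2^{(CD)^{4r+4}}\cdot2^{(CD)^{r+4}}\le2^{(CD)^{4r+5}}\le N.
\]
Draw the instances in the copies independently. The protocol finishes within $T$ rounds with
probability less than $(1-p)^{1/p}<1/2$. By averaging, the same holds for some fixed instance.
\end{proof}

\begin{corollary}
\label{cor}
For every $A\ge1$ there is an $\varepsilon>0$ such that, for all large $N$, no protocol finishes
every instance within $A(C+D)+\log^\varepsilon N$ rounds with probability at least $1/2$.
\end{corollary}

\begin{proof}
Let $h_0=(512A)^2$, $\varepsilon=1/(3h_0)$ and $C=D=\lfloor(\log N)^{1/(2h_0)}\rfloor$. Then
$h\ge h_0$. For large $N$, the bound of Theorem \ref{lower} is at least $\sqrt{h_0}\,C/128=4AC$,
whereas $A(C+D)+\log^\varepsilon N\le3AC$.
\end{proof}

\section{Conclusion}

No protocol achieves $\bigO(C+D)$ on all instances. With short control messages, this time is
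achievable as soon as $C+D$ exceeds $\sqrt{\log N}$ by a power of $\log\log N$. Below that
threshold, the worst-case slowdown compared with a central scheduler is
$(\log\log N)^{\Theta(1)}$. The upper bound is Theorem \ref{upper}, and the lower bound is Theorem
\ref{lower} for $C=D=\lfloor\sqrt{\log\log N/\log\log\log N}\rfloor$.

We have not determined the exponent of the additive term. Corollary \ref{cor} leaves room for
protocols with time $\bigO_\varepsilon(C+D+\log^\varepsilon N)$ for every $\varepsilon>0$. A
natural attempt is to repeat the repair at the edges where many trees meet. But those trees have
their roots far apart, and we do not see how to break symmetry among them quickly enough.

We also do not know whether an additive term of $\bigO(\log N)$ or less is possible when control
messages are limited to $\bigO(\log N)$ bits, or when they are forbidden altogether.

\end{document}
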